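\documentclass[12pt]{amsart}
\usepackage[a4paper, margin={1in}]{geometry}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}

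\title[Graded domains of large codegree]{Graded domains and projective varieties\\ of large codegree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X\subset\PP^N$ be an irreducible variety with arbitrary singularities. Define $\sigma(X)$ by requiring that $K+tH$, on a resolution, first acquires a section at $t=\dim X+1-\sigma(X)$. This invariant extends the degree of a lattice polytope. We show that $\sigma(X)\le s$ if and only if $X$ is fibred over a base $B$ in varieties $F$ with $\dim B+\sigma(F)\le s$ and with degree bounded in terms of $s$ alone. For every semi-standard graded domain with $\sigma\le s$, we obtain a fibration with $\dim B\le s$ and $\deg F\le(2s+3)^{4s+4}$.
\end{abstract}

\maketitle

\section{Introduction}
We work over $\CC$. Let $R=\bigoplus_{i\in\NN}R_i$ be a graded domain with $R_0=\CC$ and $\dim_\CC R_1<\infty$. It is \defn{standard graded} if $R=\CC[R_1]$, and \defn{semi-standard graded} if it is a finite $\CC[R_1]$-module. In the latter case $L=\cO(1)$ is an ample, globally generated line bundle on $X=\Proj R$. Put $n=\dim X$. The Hilbert series of $R$ is $(h_0+\dots+h_st^s)/(1-t)^{n+1}$ with $h_s\ne0$, and $(h_0,\dots,h_s)$ is the \defn{$h$-vector}.

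Katth\"an and Yanagawa \cite{KY} proved that a Cohen--Macaulay domain with $s=2$ and $h_2\le h_1$ is standard graded. Here we ask what the varieties with a short $h$-vector look like, for any $s$. We measure shortness by a birational invariant, which makes sense without the Cohen--Macaulay property. For a resolution $\widetilde X\to X$, set
\[
c(X):=\min\{t\ge1 : H^0(\widetilde X,K_{\widetilde X}+tL)\ne0\},\qquad \sigma(X):=n+1-c(X).
\]
We call $c(X)$ the \defn{codegree}. A finite projection to $\PP^n$ shows that $0\le\sigma(X)\le n$. For $n\ge1$ we have
\[
H^0(\widetilde X,K_{\widetilde X}+tL)\subseteq H^0(X,\omega_X(t))=(\omega_R)_t,
\]
so $\sigma(X)\le a(R)+\dim R$, where $a(R)$ is the $a$-invariant. Equality holds if $X$ has rational singularities and $a(R)<0$. If $R$ is Cohen--Macaulay, then $a(R)+\dim R$ is the last index $s$ of the $h$-vector.

A \defn{fibration} of $X$ is a dominant rational map $X\dashrightarrow B$ with irreducible general fibre. We write $F$ for the closure of that fibre, and $\deg F:=L^{\dim F}\cdot F$. Our main theorem characterizes the varieties with $\sigma\le s$ in terms of varieties of bounded degree.

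\begin{theorem}\label{thm:main}
For every $s\in\NN$ there is a constant $D(s)$ such that, for every standard graded domain $R$ and $X=\Proj R$, the following are equivalent:
\begin{enumerate}
\item $\sigma(X)\le s$.
\item $X$ has a fibration with $\deg F\le D(s)$ and $\dim B+\sigma(F)\le s$.
\end{enumerate}
\end{theorem}

The constant does not depend on the dimension, the degree, the regularity or the singularities of $X$. None of these is controlled by $\sigma(X)$, since every cone over a variety of dimension $s$ has $\sigma\le s$. If we drop the information on $\sigma(F)$, we get an explicit bound which holds for all semi-standard graded domains.

\begin{theorem}\label{thm:explicit}
Let $R$ be a semi-standard graded domain and $X=\Proj R$. If $\sigma(X)\le s$, for instance if $a(R)+\dim R\le s$, then $X$ has a fibration with
\[
\dim B\le s\qquad\text{and}\qquad\deg F\le(2s+3)^{4s+4}.
\]
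\end{theorem}

Both statements are special cases of Theorem~\ref{thm:general} below.

The model for these results is Ehrhart theory. If $R$ is the Ehrhart ring of a lattice polytope $P$, then $\sigma(X)$ is the degree $\deg P$ of the $h^*$-polynomial and $\deg X$ is the normalized volume $\Vol(P)$. Our fibrations respect the torus action, which gives the following.

\begin{corollary}\label{cor:polytope}
Every lattice polytope of degree $s$ has a lattice projection, along a subspace of some dimension $j\le s$, onto a lattice polytope $Q$ with $\deg Q=s-j$ and with $\Vol(Q)$ bounded in terms of $s$.
\end{corollary}

The closest earlier results are three theorems on polytopes. Batyrev and Nill \cite{BN} classified the polytopes of degree one. Haase, Nill and Payne \cite{HNP} proved that a polytope of degree $s$ is a Cayley sum of polytopes of dimension $O(s^2)$, and they suggested this as a guide to the adjunction theory of general varieties. Nill and Ziegler \cite{NZ} proved that, in each dimension, all but finitely many polytopes without interior lattice points project onto a lower-dimensional polytope with the same property. Theorem~\ref{thm:main} can be read as an analogue of the last two results for all projective varieties.

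On the geometric side, the prototype is the Del Pezzo--Bertini classification \cite{EH} of standard graded Cohen--Macaulay domains with $h$-vector $(1,h_1)$. Adjunction theory gives precise lists for small $s$ when $X$ is smooth or mildly singular, see \cite{BS,Fuj,KP}. Ambro and Ito \cite{AI} explained how Seshadri constants generalize the flatness theorem in a fixed dimension. Their point of view is the starting point of our proof.

The next example shows that $\dim B\le s$ is optimal, and that the bound on $\deg F$ has to be at least exponential.

\begin{example}\label{ex:sharp}
(1) The Segre variety $\PP^s\times\PP^m$ with $m\ge s$ has $\sigma=s$. The class of a subvariety of codimension $j<s$ is a nonnegative integral combination of classes of products of linear spaces. These have degrees $\binom{s+m-j}{s-i}>m$ with $0\le i\le j$. So bounded fibres require $\dim B\ge s$ when $m$ is large.

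(2) A smooth complete intersection of $s$ quadrics of dimension $n>2s$ has $\sigma=s$. By the Lefschetz theorem, each subvariety of codimension at most $s$ has degree divisible by $2^s$.
\end{example}

\section{Proofs of the main results}
From now on, a \defn{pair} $(X,L)$ is an irreducible projective variety together with a big and globally generated line bundle. We define $\sigma(X)$ as above, and we call $X$ \defn{hollow} if $\sigma(X)<\dim X$. For smooth $X$ this means $H^0(K_X+L)=0$. All notions are birational, so we assume that $X$ is smooth, and we resolve fibrations when this is convenient. A \defn{very general} point is one outside a countable union of proper closed subsets.

\begin{theorem}\label{thm:general}
Let $(X,L)$ be a pair and $s=\sigma(X)$.
\begin{enumerate}
\item There is a fibration with $\dim B\le s$ and $\deg F\le(2s+3)^{4s+4}$.
\item If $|rL|$ defines a birational map, then there is a fibration with $\dim B+\sigma(F)=s$ and $\deg F\le D(s,r)$, where $D(s,r)$ depends only on $s$ and $r$.
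\end{enumerate}
In both cases the fibration can be chosen invariant under the automorphisms of $(X,L)$.
\end{theorem}

Besides Kawamata--Viehweg vanishing and the basic properties of multiplier ideals $\cJ(\cdot)$ from \cite[Chapter 9]{Laz}, we use two results.

\begin{theorem}[{Demailly, see \cite[Theorem 5.1.17]{Laz}}]\label{thm:demailly}
Let $L$ be nef and big on a smooth projective variety $X$ of dimension $m$, and let $x\in X$. If $\inf_{C\ni x}(L\cdot C)/\mult_xC>m$, where $C$ runs over the irreducible curves through $x$, then $H^0(K_X+L)\ne0$.
\end{theorem}

\begin{theorem}[{Ohsawa--Takegoshi \cite{OT,Oh}}]\label{thm:OT}
Let $\cY$ be a Stein manifold, let $\zeta$ be a bounded holomorphic function with $d\zeta\ne0$ along $\cY_0=\{\zeta=0\}$, and let $\psi$ be plurisubharmonic on $\cY$. If $\theta$ is a holomorphic top form on $\cY_0$ with $\int|\theta|^2e^{-\psi}<\infty$, then there is a holomorphic top form $\Theta$ on $\cY$ with $\Theta=d\zeta\wedge\theta$ along $\cY_0$ and $\int|\Theta|^2e^{-\psi}<\infty$.
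\end{theorem}

A \defn{linear section} of $X$ is an intersection of members of a fixed base point free subsystem of $|L|$. A general one of positive dimension is smooth and irreducible.

\begin{lemma}\label{lem:basic}
Let $(X,L)$ be a pair of dimension $n$.
\begin{enumerate}
\item For $1\le m\le n$, a general linear section of dimension $m$ is hollow if and only if $\sigma(X)<m$.
\item Every fibration satisfies $c(F)\le c(X)$, that is, $\sigma(X)\le\dim B+\sigma(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $Y$ be a general member of the system and $t\ge1$. A given nonzero section of $K_X+(t+1)L$ restricts to a nonzero section of $K_Y+tL$. Conversely, every section on $Y$ lifts, because $H^1(K_X+tL)=0$. By induction, the section of dimension $m$ is hollow if and only if $H^0(K_X+(n-m+1)L)=0$.

(2) Once the fibration is a morphism, $K_F=K_X|_F$, and a given section of $K_X+tL$ does not vanish on a general fibre.
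\end{proof}

\subsection{Base loci at a general point}
The arguments of this subsection adapt the differentiation method of Ein, K\"uchle and Lazarsfeld \cite{EKL}. Similar uses of it appear in \cite{Nak,HK}, and the degree bound follows the idea of Nadel and Campana \cite{Nad,Cam}.

Let $f\colon X\to B$ be a morphism of smooth projective varieties whose general fibre is irreducible of dimension $k\ge1$. Let $M$ be a line bundle with sections on the general fibre. Write $F_x$ for the fibre through $x$, and let $V_x(t)\subseteq H^0(F_x,M)$ be the space of sections of multiplicity at least $t$ at $x$. Choose a dense open set $U\subseteq X$ such that for $x\in U$ the fibres $F_x$ are smooth and the spaces $V_x(t)$ form vector bundles $V(t)$, for all $t\geq 0$. Let $\tau$ be the largest $t$ with $V(t)\ne0$. Then
\begin{equation}\label{eq:jets}
h^0(F_x,M)\le\binom{k+\tau}{k}.
\end{equation}
Let $\Bs_t(x)\subseteq F_x$ be the base locus of $V_x(t)$, and put
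\[
\Bs_t:=\{(x,y)\in U\times_BX : y\in\Bs_t(x)\}.
\]
These closed sets increase with $t$. For $1\le t\le\tau$ they contain the diagonal and are proper subsets.

\begin{lemma}\label{lem:gap}
Let $t,e\ge1$, and let $Z$ be an irreducible component of both $\Bs_t$ and $\Bs_{t+e}$ which contains the diagonal.
\begin{enumerate}
\item If $(x,y)\in Z$, then every section in $V_x(t+e)$ has multiplicity at least $e$ at $y$.
\item There is a rational map $g$ on $X$ whose general fibres have dimension at most $\dim Z-\dim X$, such that for general $y$ it contracts every irreducible subvariety of $\Bs_e(y)$ through $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $v(x,y)$ be a Zariski local section of $V(t+e)$. Differentiating in $x$ along the fibres of $f$ lowers the order along the diagonal by at most one. So all such derivatives of order at most $e$ are local sections of $V(t)$, and they vanish on $Z$. The second projection $Z\to X$ is dominant, hence generically a submersion. Thus the $x$-directions span the normal space of $Z$ at a general point. It follows that $v$ has multiplicity at least $e$ at a general point of $Z$, hence at every point of $Z$ where it is defined. Now restrict to $\{x\}\times F_x$.

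(2) Let $Z^y:=\{x:(x,y)\in Z\}$. Over a dense open set $U'\subseteq U$, the closures of the $Z^y$ form a flat family of reduced subschemes of dimension $\dim Z-\dim X$. We may also assume that no component of $Z^y\times\{y\}$ lies in a second component of $\Bs_{t+e}$. Let $g$ be the induced map from $U'$ to the Hilbert scheme of $X$. Since $y\in Z^y$, the fibre of $g$ through $y$ lies in the closure of $Z^y$.

Let $y\in U'$, and let $W\subseteq\Bs_e(y)$ be irreducible with $y\in W$. By (1), $W\subseteq\Bs_{t+e}(x)$ for all $x\in Z^y$. So for each component $Y$ of $Z^y$, the irreducible set $Y\times W$ lies in $\Bs_{t+e}$. It contains $Y\times\{y\}$, hence it lies in $Z$. Therefore $Z^y\subseteq Z^{y'}$ for all $y'\in W$. If $y'\in U'$, the two closures have the same Hilbert polynomial, so $g(y')=g(y)$.
\end{proof}

Now let $L$ be a nef line bundle on a smooth projective variety $X$, and let $\lambda\ge1$ be an integer. An irreducible curve $C$ with a point $x$ is \defn{$\lambda$-short} if $L\cdot C\le\lambda\mult_xC$. Let $\cC$ be any set of $\lambda$-short pointed curves. Consider the rational functions on $X$ which are constant on $C$ for all $(C,x)\in\cC$ with $x$ very general. They form a subfield which is algebraically closed in $\CC(X)$. So they define a fibration, the \defn{quotient} of $X$ by $\cC$. It contracts $C$ whenever $(C,x)\in\cC$ and $x$ is very general.

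\begin{lemma}\label{lem:quotient}
If the general fibre $F$ of the quotient by $\cC$ has dimension $k$, then
\[
L^k\cdot F\le((k+1)\lambda)^k.
\]
\end{lemma}
\begin{proof}
We may assume that $k\ge1$, that $L^k\cdot F>0$, and that the quotient is a morphism $f$. Take $M=qL$ with $q$ large, and put $e=\lambda q+1$. If $(C,y)\in\cC$ with $y$ very general, then $C\subseteq F_y$. Since $e\mult_yC>M\cdot C$, we even have $C\subseteq\Bs_e(y)$.

Suppose that $\tau\ge(k+1)e$. Choose components $Z_1\subseteq\dots\subseteq Z_{k+1}$ of $\Bs_e,\Bs_{2e},\dots,\Bs_{(k+1)e}$ which contain the diagonal. As $0\le\dim Z_i-\dim X\le k-1$, two consecutive ones coincide. Lemma~\ref{lem:gap} gives a map $g$ with general fibres of dimension less than $k$, which contracts all these curves $C$. By the definition of $f$, the map $g$ is then constant on $F$, a contradiction.

Hence $\tau<(k+1)(\lambda q+1)$. Insert this into \eqref{eq:jets} and let $q\to\infty$.
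\end{proof}

\subsection{Lifting fibrations from linear sections}
The bound in Lemma~\ref{lem:quotient} grows with the dimension. We therefore apply it only to linear sections of dimension at most $2s+2$, and we show that one of the resulting fibrations comes from $X$.

Let $(X,L)$ be a pair of dimension $n$, and let $\varphi\colon X\to\PP^N$ be given by $|L|$. For $1\le m\le n$, let $G_m$ be the Grassmannian of linear subspaces $\Lambda\subseteq\PP^N$ of codimension $n-m$. Put $X_\Lambda:=\varphi^{-1}(\Lambda)$ and
\[
\cX_m:=\{(\Lambda,x)\in G_m\times X : x\in X_\Lambda\}.
\]
This is a Grassmann bundle over $X$.

\begin{proposition}\label{prop:lift}
Suppose that $s:=\sigma(X)<n$, and let $\lambda\ge s+2$ be an integer. Then $X$ has a fibration $f$, invariant under the automorphisms of $(X,L)$, such that
\begin{enumerate}
\item $\dim B\le s$ and $\deg F\le((2s+3)\lambda)^{2s+2}$;
\item for very general $(\Lambda,x)\in\cX_{s+1}$, it contracts every $\lambda$-short curve $(C,x)$ with $C\subseteq X_\Lambda$.
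\end{enumerate}
\end{proposition}
\begin{proof}
Let $f_m$ be the quotient of $\cX_m$ by all $\lambda$-short curves which lie in a fibre of $\cX_m\to G_m$. Its fibre through a general point $(\Lambda,x)$ is a subvariety $F_\Lambda(x)\subseteq X_\Lambda$. Let $j_m$ be the codimension of $F_\Lambda(x)$ in $X_\Lambda$. By Lemma~\ref{lem:quotient},
\begin{equation}\label{eq:degm}
\deg F_\Lambda(x)\le((m+1)\lambda)^m.
\end{equation}
For $m=s+1$, the general $X_\Lambda$ is hollow by Lemma~\ref{lem:basic}. By Theorem~\ref{thm:demailly} it has a $\lambda$-short curve at each point. Hence $j_{s+1}\le s$.

\smallskip
\emph{Step 1: comparing consecutive dimensions.} Let $s+1\le m<n$. We claim that for a general triple $(\Lambda\subset\Lambda^+,x)$ with $\Lambda\in G_m$, $\Lambda^+\in G_{m+1}$ and $x\in X_\Lambda$,
\begin{equation}\label{eq:incl}
F_\Lambda(x)\subseteq F_{\Lambda^+}(x).
\end{equation}
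Let $h$ be a rational function on the base of $f_{m+1}$, viewed on $\cX_{m+1}$. The rational map $(z,\Lambda,x)\mapsto(\langle\Lambda,z\rangle,x)$ from $\PP^N\times\cX_m$ to $\cX_{m+1}$ is dominant. Moreover, a short curve in $X_\Lambda$ is a short curve in $X_{\langle\Lambda,z\rangle}$. So for very general $z$, the function $(\Lambda,x)\mapsto h(\langle\Lambda,z\rangle,x)$ belongs to the field defining $f_m$. Thus it is constant on $F_\Lambda(x)$, which proves \eqref{eq:incl}.

Let $X^{(2)}:=\{(x,y)\in X^2:\varphi(x)\ne\varphi(y)\}$ and
\[
I_m:=\{(\Lambda,x,y)\in G_m\times X^{(2)} : x,y\in X_\Lambda\}.
\]
This is a Grassmann bundle over $X^{(2)}$. Let $E_m\subseteq I_m$ be the closure of the set of $(\Lambda,x,y)$ with $(\Lambda,x)$ general and $y\in F_\Lambda(x)$. The fibres $F_\Lambda(x)$ have positive dimension for all $m\ge s+1$ by \eqref{eq:incl}, so $E_m$ is irreducible of codimension $j_m$.

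The variety $J$ of quadruples $(\Lambda\subset\Lambda^+,x,y)$ with $(\Lambda,x,y)\in I_m$ is a projective bundle over both $I_m$ and $I_{m+1}$. The preimages of $E_m$ and $E_{m+1}$ in $J$ are closed and irreducible, of codimensions $j_m$ and $j_{m+1}$. By \eqref{eq:incl}, the first is contained in the second. Hence $j_{m+1}\le j_m$, and in case of equality the two preimages coincide.

If $n\le2s+2$, then $f:=f_n$ is a fibration of $\cX_n=X$ with the required properties, by \eqref{eq:degm} and \eqref{eq:incl}. So let $n\ge2s+3$. The $s+2$ numbers $j_{s+2}\ge\dots\ge j_{2s+3}$ lie between $0$ and $s$. Hence we can fix $m$ with
\[
s+2\le m\le2s+2\qquad\text{and}\qquad j:=j_m=j_{m+1}.
\]
Put $k:=m-j$, and note that $k\ge2$.

\smallskip
\emph{Step 2: the relation $E_m$ does not depend on $\Lambda$.} Fix $(x,y)\in X^{(2)}$. Let $\Lambda,\Lambda'\in G_m$ contain $\varphi(x)$ and $\varphi(y)$ and lie in a common $\Lambda^+\in G_{m+1}$. By Step 1,
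\[
(\Lambda,x,y)\in E_m\iff(\Lambda^+,x,y)\in E_{m+1}\iff(\Lambda',x,y)\in E_m.
\]
Any two subspaces in $G_m$ through $\varphi(x)$ and $\varphi(y)$ are joined by a chain of such moves. Therefore $E_m$ is the full preimage of a closed irreducible subset $Z\subseteq X^{(2)}$ of codimension $j$.

\smallskip
\emph{Step 3: $Z$ defines a fibration.} Let $Z_x\subseteq X$ be the closure of $\{y:(x,y)\in Z\}$. Both $E_m\to\cX_m$ and $\cX_m\to X$ have irreducible general fibres. So for general $x$, the set $Z_x$ is irreducible of dimension $n-j$, and it contains $x$. Consequently $Z\times_XZ$ has a unique component $T$ dominating $X$, and $\dim T=3n-2j$.

The quadruples $(\Lambda,x,y,z)$ with $(\Lambda,x)$ general and $y,z\in F_\Lambda(x)$ form a variety of dimension $\dim G_m+m+2k$. It maps to $T$. Since $k\ge2$, the points $\varphi(x),\varphi(y),\varphi(z)$ are in general not collinear, so they impose $3(n-m)$ conditions on $\Lambda$. The image therefore has dimension at least
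\[
m+2k+3(n-m)=3n-2j,
\]
and it is dense in $T$. For a general quadruple we have $F_\Lambda(y)=F_\Lambda(x)\ni z$, and so $(y,z)\in Z$. This shows that $Z_x\subseteq Z_y$ for general $(x,y)\in Z$. Both sets are irreducible of the same dimension, so they are equal.

It follows that the rational map $f\colon x\mapsto[Z_x]$ to the Hilbert scheme is a fibration onto its image, with general fibre $F=Z_x$. Its base has dimension $j\le s$. For general $(\Lambda,x)\in\cX_m$, Bertini's theorem shows that $F\cap X_\Lambda$ is reduced and irreducible of dimension $k$. It contains $F_\Lambda(x)$, so it equals $F_\Lambda(x)$. Now (1) follows from \eqref{eq:degm}, and (2) follows from \eqref{eq:incl}. Every step commutes with the automorphisms of $(X,L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general} (1) and Theorem~\ref{thm:explicit}]
If $\sigma(X)=n$, take the identity of $X$. Otherwise apply Proposition~\ref{prop:lift} with $\lambda=\sigma(X)+2$.
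\end{proof}

\subsection{Hollow fibres}
To control $\sigma(F)$, we have to extend adjoint sections from the fibres to a linear section of dimension $s+1$. The induction needs sections which lie in a multiplier ideal. Recall that the space $H^0((K_X+L)\otimes\cJ(D))$ does not change when $X$ is blown up and $D$ is pulled back. We treat small and large degree separately, as McKernan \cite{McK} does for Fano varieties.

\begin{lemma}\label{lem:small}
Given $m,r,\delta\ge1$, there is a rational $\varepsilon>0$ with the following property. If $(X,L)$ is a pair of dimension $m$ with $L^m\le\delta$ and $|rL|$ birational, then
\[
H^0((K_X+L)\otimes\cJ(\varepsilon D))=H^0(K_X+L)
\]
for every effective $\QQ$-divisor $D\sim_\QQ L$.
\end{lemma}
\begin{proof}
General sections of $rL$ give a birational morphism from $X$ onto a hypersurface $H\subset\PP^{m+1}$ of degree at most $r^m\delta$. These hypersurfaces form a bounded family. By noetherian induction, they have resolutions $Y$ carrying very ample divisors $A$ with $\cO_H(1)\cdot A^{m-1}\le b$, where $b$ depends only on $m,r,\delta$.

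The bundle $L$ is globally generated and numerically trivial on the fibres of $X\to H$. So $L$ and $D$ are pulled back from the normalization of $H$, and we may replace $X$ by $Y$. Then $\mult_yD\le D\cdot A^{m-1}\le b$ for all $y\in Y$. Hence $\cJ(\varepsilon D)=\cO_Y$ for $\varepsilon<1/b$, by \cite[Proposition 9.5.13]{Laz}.
\end{proof}

The next proof uses leading exponents at a general point, as in the theory of infinitesimal Newton--Okounkov bodies (cf.\ \cite{FL}). It then applies Theorem~\ref{thm:OT} to a weighted deformation to the normal cone, in the spirit of \cite{BL}.

\begin{lemma}\label{lem:large}
Given $m\ge1$ and a rational number $0<\gamma\le1/2$, there is an integer $\delta$ with the following property. Every pair of dimension $m$ with $L^m>\delta$ has a fibration with $\dim B\ge1$, whose general fibre $F$ carries an effective $\QQ$-divisor $D'\sim_\QQ\gamma'L|_F$ with $\gamma'<\gamma$, such that
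\[
H^0\big(F,(K_F+L)\otimes\cJ(\gamma D|_F+D')\big)\ne0\ \Longrightarrow\ H^0\big(X,(K_X+L)\otimes\cJ(\gamma D)\big)\ne0
\]
for every effective $D\sim_\QQ L$ whose support does not contain $F$.
\end{lemma}
\begin{proof}
\emph{Step 1: the fibration.} We use the notation before Lemma~\ref{lem:gap} for the map from $X$ to a point, with $M=qL$ and $V=H^0(X,qL)$. Choose $q$ so large that $\dim V\ge q^mL^m/(2\cdot m!)$. By \eqref{eq:jets} we may also assume that $\tau\ge2^m$ and
\begin{equation}\label{eq:tau}
\tau\ge q\,(L^m)^{1/m}/3.
\end{equation}
Put $t_0=\lfloor\tau/2^m\rfloor$. Choose components $Z_0\subseteq\dots\subseteq Z_m$ of $\Bs_{t_0},\Bs_{2t_0},\dots,\Bs_{2^mt_0}$ containing the diagonal. Two consecutive ones coincide. So there are $t\ge\tau/2^{m+1}$ and a common component $Z$ of $\Bs_t$ and $\Bs_{2t}$. Write $\dim Z=m+k$ and $j=m-k\ge1$.

For general $x$, let $F$ be a component of $\{y:(x,y)\in Z\}$ through $x$. It has dimension $k$, and the map $g$ of Lemma~\ref{lem:gap} with $e=t$ contracts it. So $F$ is the general fibre of the Stein factorization of $g$. This is our fibration.

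The variety $F$ is a component of the base locus of $V_x(2t)$. By Lemma~\ref{lem:gap} (1), all members of this system have multiplicity at least $t$ along $F$. Start with the cycle $X$, intersect $j$ times with a general member, and keep at each stage only the components which contain $F$. All these intersections are proper. Each multiplies the multiplicity along $F$ by at least $t$ (see \cite[Section 12.4]{Ful}), and it multiplies the degree by at most $q$, because $L$ is nef. Hence
\begin{equation}\label{eq:bezout}
t^j\deg F\le q^jL^m.
\end{equation}

\smallskip
\emph{Step 2: leading exponents.} Make the fibration a morphism $X\to B$. Let $F$ be the fibre over a general point $b$, and let $y_1,\dots,y_j$ be rational functions on $B$ which are local coordinates centred at $b$. Near a general point of $F$, complete them to coordinates $(y,z)$ and expand $v\in V\setminus\{0\}$ as $\sum_\beta g_\beta(z)y^\beta$. The \emph{leading exponent} of $v$ is the least $\beta$ with $g_\beta\ne0$ in the graded lexicographic order. The leading coefficient $g_\beta$ is then a global section of $qL|_F$.

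Let $S\subset\NN^j$ be the set of leading exponents. All $\beta\in S$ satisfy $|\beta|\le\tau$, and $\dim V\le|S|\cdot h^0(F,qL)$. A nondegenerate variety has degree greater than its codimension, so
\[
h^0(F,qL)\le q^k\deg F+k\le mq^k\deg F.
\]
Together with \eqref{eq:bezout}, this gives
\begin{equation}\label{eq:S}
|S|\ge\frac{t^j}{2m\cdot m!}.
\end{equation}

If $\beta\in S$ and $\beta_i>0$, then $\beta-e_i\in S$. Indeed, since $b$ is general, the spaces of sections with leading exponent at least $\beta$ form a vector bundle near $b$. So a section with leading exponent $\beta$ at $b$ moves in a holomorphic family
\[
v_{b'}=\sum_{\alpha\ge\beta}g_\alpha(b',z)\,(y-y(b'))^\alpha\in V.
\]
Its derivative with respect to $y_i(b')$ at $b'=b$ lies in $V$ and has leading exponent $\beta-e_i$.

Let $w_i$ be maximal with $w_ie_i\in S$. By the property just proved, $|S|\le(w_i+1)(\tau+1)^{j-1}$. Now \eqref{eq:S} and \eqref{eq:tau} give $w_i+1\ge\kappa\,q\,(L^m)^{1/m}$, where $\kappa>0$ depends only on $m$. So if $\delta$ is large in terms of $m$ and $\gamma$, then all $w_i$ are positive and
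\[
\gamma':=\sum_{i=1}^j\frac q{w_i}<\gamma.
\]
Choose $v_i\in V$ with leading term $g_iy_i^{w_i}$, and put $D':=\sum_i\dv(g_i)/w_i\sim_\QQ\gamma'L|_F$.

\smallskip
\emph{Step 3: extension.} Choose positive integers $a_1,\dots,a_j$ such that, when $y_i$ has weight $a_i$, the leading term of each $v_i$ is its only term of least weight. For example, take $a_i=p^{j+1}+p^{j-i}$ with $p>\tau$. Let $X^\circ\subseteq X$ be an affine open set on which $L$ is trivial and $y\colon X^\circ\to\CC^j$ is a smooth morphism with $y^{-1}(0)=F^\circ:=F\cap X^\circ\ne\emptyset$. Consider the Stein manifold
\[
\cY:=\{(x,u,\zeta)\in X^\circ\times\CC^j\times\CC : |\zeta|<1,\ y_i(x)=\zeta^{a_i}u_i\text{ for all }i\}.
\]
The function $\zeta$ is a submersion. Its zero fibre is $F^\circ\times\CC^j$, and its other fibres are isomorphic to $X^\circ$. The function $\widetilde v_i:=\zeta^{-a_iw_i}v_i$ is holomorphic on $\cY$ and restricts to $g_iu_i^{w_i}$ on the zero fibre.

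Put $\phi:=\log\sum|\ell|^2$, where $\ell$ runs over a basis of $H^0(X,L)$. Write $D=\dv(d)/l$ with $d\in H^0(X,lL)$, and put $\phi_D:=\frac1l\log|d|^2$. Then
\[
\psi:=(1-2\gamma)\phi+\gamma\phi_D+\frac\gamma q\log\Big(e^{q\phi}+\sum_i|\widetilde v_i|^2\Big)
\]
is plurisubharmonic on $\cY$. Let $\omega$ be a nonzero section of $(K_F+L)\otimes\cJ(\gamma D|_F+D')$, viewed as a top form on $F^\circ$, and let $\theta:=\omega\wedge du_1\wedge\dots\wedge du_j$. Substitute $u_i=(e^{q\phi/2}/|g_i|)^{1/w_i}u_i'$. Up to a constant, $\int|\theta|^2e^{-\psi}$ becomes
\[
\int_{F^\circ}|\omega|^2e^{-(1-\gamma-\gamma')\phi-\gamma\phi_D}\prod_i|g_i|^{-2/w_i}\ \cdot\ \int_{\CC^j}\Big(1+\sum_i|u_i'|^{2w_i}\Big)^{-\gamma/q}.
\]
The first factor is finite by the analytic description of multiplier ideals. The second is finite because $\sum_i1/w_i<\gamma/q$.

Let $\Theta$ be the extension given by Theorem~\ref{thm:OT}. By Fubini's theorem, for almost all small $\zeta\ne0$ the form $\Theta/d\zeta$ on the fibre $X^\circ$ is nonzero and square integrable with weight $e^{-\psi}$. On this fibre, $\psi$ differs from $(1-\gamma)\phi+\gamma\phi_D$ by a bounded function, because $|v_i|^2e^{-q\phi}$ is bounded. Square integrable holomorphic sections extend across $X\setminus X^\circ$. So we obtain a nonzero section of $(K_X+L)\otimes\cJ(\gamma D)$.
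\end{proof}

\begin{proposition}\label{prop:hollow}
Given $m\ge0$ and $r\ge1$, there are an integer $\lambda=\lambda(m,r)\ge1$ and a rational number $0<\varepsilon\le1$ with the following property. Let $(X,L)$ be a pair of dimension at most $m$ with $|rL|$ birational. Let $f$ be a fibration which contracts every curve of degree at most $\lambda$ through a very general point. If the general fibre of $f$ is not hollow, then
\[
H^0((K_X+L)\otimes\cJ(\varepsilon D))\ne0
\]
for every effective $D\sim_\QQ L$. In particular, $X$ is not hollow.
\end{proposition}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Let $\lambda'$ and $\varepsilon'$ be the constants for $m-1$, and put $\gamma=\varepsilon'/2$. Take $\delta$ from Lemma~\ref{lem:large} and put $\lambda=\max(\lambda',\delta)$. Let $\varepsilon$ be the minimum of $\gamma$ and the constant of Lemma~\ref{lem:small} for $m,r,\delta$. We may assume that $\dim X=m$.

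Suppose that $L^m\le\delta$. Two general points of $X$ lie on an irreducible linear section of dimension one, which has degree at most $\lambda$. So $f$ is constant and $X$ is not hollow. The claim follows from Lemma~\ref{lem:small}.

Suppose that $L^m>\delta$. Let $g$ be the fibration of Lemma~\ref{lem:large}, and let $Y$ be a very general fibre of $g$. Then $\dim Y<m$, the system $|rL|$ is birational on $Y$, and $Y$ is not contained in the support of $D$. Let $f'$ be the Stein factorization of $f|_Y$. It contracts every curve of degree at most $\lambda'$ through a very general point of $Y$. Its general fibre is a component of a general fibre of $(f,g)$. So it is also the general fibre of the fibration induced by $g$ on a general fibre of $f$. By Lemma~\ref{lem:basic} (2), it is not hollow.

The divisor $\gamma D|_Y+D'$ is $\QQ$-linearly equivalent to $(\gamma+\gamma')L|_Y$, and $\gamma+\gamma'<\varepsilon'$. By induction, $(K_Y+L)\otimes\cJ(\gamma D|_Y+D')$ has a nonzero section. Now apply Lemma~\ref{lem:large}.
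\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general} (2) and Theorem~\ref{thm:main}]
If $s=\sigma(X)$ equals $n$, take the identity of $X$. Otherwise let $f$ be the fibration of Proposition~\ref{prop:lift} for $\lambda=\max(s+2,\lambda(s+1,r))$. Then $\dim B\le s$ and
\[
\deg F\le D(s,r):=((2s+3)\lambda)^{2s+2}.
\]
Let $\Lambda\in G_{s+1}$ be very general. Then $X_\Lambda$ is hollow, and $|rL|$ is birational on it. The restriction of $f$ to $X_\Lambda$ is a fibration. Its general fibre $F\cap X_\Lambda$ is a general linear section of $F$ of dimension $s+1-\dim B\ge1$. Curves of degree at most $\lambda$ are $\lambda$-short at each of their points, so this fibration satisfies the hypothesis on curves in Proposition~\ref{prop:hollow}. Hence $F\cap X_\Lambda$ is hollow.

By Lemma~\ref{lem:basic} (1), this means that $\sigma(F)\le s-\dim B$. The opposite inequality is Lemma~\ref{lem:basic} (2). This proves Theorem~\ref{thm:general} (2).

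In Theorem~\ref{thm:main}, the implication (1)$\Rightarrow$(2) is the case $r=1$, with $D(s):=\max_{s'\le s}D(s',1)$. The converse is again Lemma~\ref{lem:basic} (2).
\end{proof}

\section{Further Discussion on Cohen--Macaulay domains and Ehrhart rings}

\subsection{Direct Applications of Theorem~\ref{thm:general}}
In the setting of \cite{KY}, the birationality hypothesis holds automatically.

\begin{corollary}\label{cor:CM}
Let $R$ be a semi-standard graded Cohen--Macaulay domain with $h$-vector $(h_0,\dots,h_s)$. Then $X=\Proj R$ has a fibration with $\dim B+\sigma(F)=\sigma(X)\le s$ and with $\deg F$ bounded in terms of $s$. If $X$ has rational singularities and $s<\dim R$, then $\dim B+\sigma(F)=s$.
\end{corollary}
\begin{proof}
An Artinian reduction of $R$ vanishes in degrees above $s$. So $R_{i+1}=R_1R_i$ for $i\ge s$, and $rL$ is very ample for $r=\max(s,1)$. Apply Theorem~\ref{thm:general} (2), together with the comparison of $\sigma(X)$ and $s$ from the introduction.
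\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:polytope}]
Apply Corollary~\ref{cor:CM} to the Ehrhart ring of $P$, working on a toric resolution with torus $T$. The fibration is $T$-invariant, so its fibres in $T$ are the cosets of a subtorus $T'$. The restriction of characters to $T'$ is a lattice projection whose kernel has rank $j=\dim B$. Let $Q$ be the image of $P$. The normalization of $F$, polarized by $L$, is the toric variety of $Q$. Hence $\deg F=\Vol(Q)$ and $\sigma(F)=\deg Q$.
\end{proof}

\begin{remark}
The same argument with Theorem~\ref{thm:general} (1) gives a projection along at most $s$ directions onto a polytope of normalized volume at most $(2s+3)^{4s+4}$. Here we lose the information on its degree.
\end{remark}

\subsection{About varieties with \texorpdfstring{$\sigma=2$}{sigma = 2}}
By Lemma~\ref{lem:basic} and Riemann--Roch on a curve section, $\sigma(F)=0$ holds if and only if $\deg F=1$. So in Theorem~\ref{thm:main}, the fibres are linear spaces whenever $\dim B=s$. For $s=2$ we obtain the following version of the classical adjunction-theoretic list, without any assumption on singularities.

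\begin{corollary}
Let $X\subset\PP^N$ be irreducible with $\sigma(X)=2$. Then one of the following holds:
\begin{enumerate}
\item $\deg X\le D(2)$.
\item $X$ is fibred over a curve in varieties $F$ with $\sigma(F)=1$ and $\deg F\le D(2)$.
\item $X$ is fibred over a surface in linear spaces.
\end{enumerate}
\end{corollary}
\begin{proof}
These are the cases $\dim B=0,1,2$ of Theorem~\ref{thm:general} (2) with $r=1$.
\end{proof}

\begin{remark}
(1) Suppose that a general linear section of $X$ of dimension $s\ge1$ has geometric genus zero. By adjunction, the general section of dimension $s+1$ is hollow, so $\sigma(X)\le s$. Thus our theorems apply to all such varieties.

(2) The constant $D(s)$ is not explicit, because Lemma~\ref{lem:small} uses noetherian induction. For Theorem~\ref{thm:explicit}, the optimal bound lies between $2^s$ and $(2s+3)^{4s+4}$.

(3) We do not know whether Theorem~\ref{thm:main} holds for all semi-standard graded domains, that is, whether $D(s,r)$ can be chosen independent of $r$. The number $r$ enters only through Lemma~\ref{lem:small}. Characteristic zero is used in Lemma~\ref{lem:gap}, in the vanishing theorems and in Theorem~\ref{thm:OT}.
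\end{remark}

\end{document}
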